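\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\isl}{\ddot{\mathcal O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title[Widths of all shape resonances near the bottom]{Widths of All Shape Resonances near the Bottom of a Smooth Well}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a smooth potential have a non-degenerate well in an island, with bottom $E_0$ and Agmon distance $S$ from the well to the sea. We prove that \emph{every} semiclassical resonance with real part $E$ in a fixed neighborhood of $E_0$ has width at least $c\,h^{1/2}e^{-(2S+C|E-E_0|)/h}$. Nothing is assumed about the resonant state, the motion in the well or the caustic set. The constant $2S$ and the power of $h$ are optimal, so this identifies the constant in Burq's general lower bound at the bottom of the well. We obtain the corresponding resolvent estimate, and the same lower bound for the splitting of every excited level near the bottom of a mirror-symmetric double well. The main tool is a reverse Agmon estimate, uniform in the quantum numbers, which comes from a backward uniqueness argument along the minimal geodesics.
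\end{abstract}

\maketitle

\section{Introduction}

We study the resonances of
$$P=-h^2\Delta+V(x)\quad\text{on }L^2(\R^n)$$
when $V$ has a \emph{well in an island}: a non-degenerate local minimum $E_0=V(x_0)$, separated by a barrier from the \emph{sea}, where the particle escapes. The states of the well leak through the barrier and give rise to shape resonances $\rho$. An interval $[E_0,E_0+\eps_0]$ contains the real parts of about $h^{-n}$ of them, and Agmon estimates show that their widths $|\im\rho|$ are exponentially small \cite{HS2,NSZ}. Lower bounds are harder. An excited state oscillates, and it could be abnormally small along the few paths that carry the tunneling.

Three kinds of lower bounds are known when $n\geq2$. Burq \cite{Bu} proved that $|\im\rho|\geq e^{-C/h}$ for all resonances in a compact range of positive energies, with a constant $C$ that is not identified geometrically. For the lowest resonance, Helffer and Sj\"ostrand \cite{HS2} (analytic $V$) and Fujii\'e, Lahmar-Benbernou and Martinez \cite{FLM} (smooth $V$) found the full asymptotics under a hypothesis on the caustic set. The exponent is then $2S$, where $S$ is the Agmon distance from $x_0$ to the sea. Their proofs follow a WKB solution from the bottom of the well, a method designed for bounded quantum numbers. Finally, at a fixed energy above $E_0$ and for analytic $V$, Dalla Venezia and Martinez \cite{DM} obtained the Agmon exponent under an assumption on the state itself, namely that it is not exponentially small where the minimal geodesics leave the well. This assumption is necessary and can fail \cite[Remark 4.3]{DM}; see \cite{DJ} for the effect of angular momentum. Assumptions of the same nature occur in the reverse Agmon estimates of Toth and Wu \cite{TW}.

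The splitting in a symmetric double well has a parallel history. See \cite{Si,HS1} for the ground state, \cite{Ma} for excited states of analytic potentials, \cite{AR} for states attached to Diophantine tori, and \cite{FSW} for fixed excited levels of two separated wells.

Our purpose is to prove a bound that applies to all states, like that of \cite{Bu}, and has the exponent and prefactor of \cite{HS2,FLM}. We show that
$$|\im\rho|\ \geq\ c\,h^{1/2}\,e^{-(2S+C|\re\rho-E_0|)/h}$$
for every resonance with real part in an $h$-independent neighborhood of $E_0$ (Theorem \ref{main}). In particular $h\ln|\im\rho|\to-2S$ along every sequence of shape resonances tending to $E_0$, however fast the quantum numbers grow. In the setting of \cite{FLM}, a state with $N$ quanta outlives the lowest one by a factor $C^N$ at most, for all $N$ up to $c/h$.

No approximate solution is constructed. The proof has three parts.
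\begin{enumerate}
\item We observe the state from a frame moving along a geodesic $x(t)$, $t\leq0$, issued from $x_0$. With a suitable weight, the stationary equation becomes a heat equation, whose generator tends to $P-E$ exponentially fast as $t\to-\infty$. Its Rayleigh quotient $\E(t)$ starts from $0$ and stays below $C(|E-E_0|+h)e^{\omega t}$. This bound is integrable in time, and it yields a reverse Agmon estimate.
\item We superpose these estimates. This gives a level surface near the shore on which the state is large and oscillates slowly.
\item We carry this information into the sea by a monotone quantity built on the modulus of the Airy functions, which loses no power of $h$. In the sea the state is controlled by the width.
\end{enumerate}
Part 1 uses the logarithmic convexity method of Agmon and Nirenberg \cite{AN}, with Gaussian weights as in \cite{Po,EKPV}. Frequency functions were applied to the growth of eigenfunctions of drift Laplacians in \cite{CM}. The quantity in Part 3 is a variant of the energy functionals of \cite{CV,Da}, and a Carleman estimate was already used to cross the shore in \cite{DM}.

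The results are stated in \S2, and \S3 contains the a priori estimates. Parts 1 and 2 are carried out in \S4, and Part 3 in \S5. The main theorem is proved in \S6, and the double well is treated in \S7.

\section{Assumptions and Main Results}

We make the first three assumptions of \cite{FLM}.
\begin{itemize}
\item[\bf(A1)] $V\in C^\infty(\R^n;\R)$. Outside some ball, $V$ extends holomorphically to a sector $|\im x|<\sigma_0|\re x|$, where it is $O(|x|^{-\sigma_1})$, with $\sigma_0,\sigma_1>0$.
\item[\bf(A2)] There are $E_0>0$, a bounded domain $\isl$ with smooth boundary $Y$, and $x_0\in\isl$, such that $V=E_0$ on $Y\cup\{x_0\}$, $V>E_0$ on $\isl\setminus\{x_0\}$, and $V''(x_0)>0$.
\item[\bf(A3)] With $p=\xi^2+V$, every trajectory of $H_p$ in $p^{-1}(E_0)$ above $\R^n\setminus\isl$ tends to infinity in both time directions.
\end{itemize}
By (A3), $\nabla V\neq0$ on $Y$.

Fix $R_0$ so large that $\overline\isl\subset\{|x|<R_0\}$, that $V$ is analytic near $\{|x|\geq R_0\}$, and that $|V|+|x\cdot\nabla V|\leq E_0/4$ there. Let $F(x)=\zeta(|x|)x$, where $\zeta$ is smooth and nondecreasing, equal to $0$ on $[0,R_0]$ and to $1$ on $[2R_0,\infty)$. Put $\mathcal U_\nu w=\det(1+\nu\,dF)^{1/2}w(x+\nu F(x))$, and let $P_\theta$ be the continuation of $\mathcal U_\nu P\mathcal U_\nu^{-1}$ to $\nu=i\theta$. We use the following standard facts \cite{Hu}. The operator $P_\theta-z$ is Fredholm of index $0$ off the half-line $(1+i\theta)^{-2}\R_+$. The eigenvalues of $P_\theta$ between this half-line and $\R_+$ are the resonances in that sector, and do not depend on $\theta$ or $F$. Moreover $\chi(P-E-i0)^{-1}\chi=\chi(P_\theta-E)^{-1}\chi$ if $\supp\chi\subset\{|x|<R_0\}$. \emph{We always take $\theta=h$.}

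Let $d$ be the distance defined by $(V-E_0)_+dx^2$, and set
$$\phi(x)=d(x_0,x),\qquad S=d(x_0,Y).$$
Let $\Gamma$ be the set of points at which a minimal geodesic from $x_0$ to $Y$ first meets $Y$. These are the points of interaction of \cite{FLM}. We denote by $N_\Gamma(h)\geq1$ the largest cardinality of a $\sqrt h$-separated subset of $\Gamma$. To a real energy $E$ we associate
$$\eps=|E-E_0|+h .$$

\begin{thm}\label{main}
Assume (A1)--(A3). There exist $C,\eps_0>0$ such that, whenever $\eps\leq\eps_0$, every resonance $\rho$ with $\re\rho=E$ satisfies
\begin{equation}\label{width}
|\im\rho|\geq h^{1/2}N_\Gamma(h)\,e^{-(2S+C\eps)/h}.
\end{equation}
Moreover, for $\chi\in C_0^\infty(\R^n;[0,1])$, and with $C,\eps_0$ depending on $\chi$,
\begin{equation}\label{resolv}
\|\chi(P-E\mp i0)^{-1}\chi\|\leq h^{-1/2}N_\Gamma(h)^{-1}e^{(2S+C\eps)/h}.
\end{equation}
\end{thm}

\begin{cor}\label{gamow}
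As $\eps\to0$, one has $h\ln|\im\rho|\to-2S$, uniformly over the resonances with $\re\rho=E$ and $|\im\rho|\leq h^2$.
\end{cor}

\begin{rem}
Under the additional assumption (A4) of \cite{FLM}, $\Gamma$ is a manifold of dimension $n_\Gamma$, so $N_\Gamma(h)\asymp h^{-n_\Gamma/2}$. The main theorem of \cite{FLM} says that the lowest resonance $\rho_0$ then has $|\im\rho_0|\asymp h^{(1-n_\Gamma)/2}e^{-2S/h}$. Thus both the exponent and the prefactor in (\ref{width}) are attained, and (\ref{width}) reads $|\im\rho|\geq e^{-C\eps/h}|\im\rho_0|$. We do not determine the best constant $C$.
\end{rem}

Behind Theorem \ref{main} is a lower bound for the states themselves. Let $\Omega$ consist of $x_0$ and of the points of $\{\phi<S\}$ that are interior to some minimal geodesic issued from $x_0$. This set is open and dense in $\{\phi<S\}$ (see \S4).

\begin{thm}\label{reverse}
Let $\rho$ be as in Corollary \ref{gamow}, with $P_\theta u=\rho u$ and $\|u\|=1$. For every compact $\K\subset\Omega$ there is $C>0$ such that, for $\eps$ small and all $x\in\K$,
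$$\int_{|y-x|\leq C\sqrt\eps}e^{2\phi(y)/h}|u(y)|^2dy\geq e^{-C\eps/h}.$$
For every non-empty open set $O\subset\{\phi<S\}$, one has $h\ln\|u\|_{L^2(O)}\to-\inf_O\phi$ as $\eps\to0$.
\end{thm}

The last statement is the analogue, for all excited states, of Simon's theorem on the ground state \cite{Si}. Finally, we consider double wells.
\begin{itemize}
\item[\bf(B)] $V\in C^\infty(\R^n;\R)$ is even in $x_1$. It reaches its minimum $E_0$ only at a point $x_0\in\{x_1<0\}$ and at its mirror image. Also $V''(x_0)>0$ and $\liminf_{|x|\to\infty}V>E_0$.
\end{itemize}
In this case we put $Y=\{x_1=0\}$ and define $\phi$, $S$, $\Gamma$ and $N_\Gamma$ as before, so that $2S$ is the distance between the wells. Let $\lambda_k^+$ and $\lambda_k^-$ be the $k$-th eigenvalues of $P$ on even and on odd functions of $x_1$.

\begin{thm}\label{double}
Assume (B). There exist $C,\eps_0>0$ such that, for all $h$ and $k$ with $\eps:=\lambda_k^--E_0+h\leq\eps_0$,
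$$\lambda_k^--\lambda_k^+\geq h^{1/2}N_\Gamma(h)\,e^{-(2S+C\eps)/h}.$$
\end{thm}

In what follows, $\eps$ is always small enough, constants do not depend on $(h,E,u)$, and $o(1)$ refers to $\eps\to0$. We write $\|u\|_{H^1_h}^2=\|u\|^2+\|h\nabla u\|^2$. A quantity is \emph{negligible} if it is $O(e^{-c/h})$ for some fixed $c>0$; it is then smaller than $h^ke^{-C\eps/h}$ for any given $k$ and $C$. Since $\eps\geq h$, positive constants can be absorbed in $e^{-C\eps/h}$.

\section{A Priori Estimates}

\subsection{Coordinates near the Boundary}\label{coord}
By Lemma \ref{airycoord} in the appendix, there is a smooth function $s$ near $Y$, vanishing on $Y$ and negative in $\isl$, with $\nabla s\neq0$ and
\begin{equation}\label{eik}
V-E_0=Q(s)|\nabla s|^2,\qquad Q(s)=-s .
\end{equation}
We use coordinates $(s,x')\in[-\delta,\delta]\times Y$, with $x'$ constant along the flow of $\nabla s$. The number $\delta>0$ is small and depends only on $V$ and $R_0$. For $s\leq0$, the function $\psi=\int_s^0\sqrt Q$ satisfies $|\nabla\psi|^2=V-E_0$. Hence $\psi=d(\cdot,Y)$, and the curves $x'=\text{const}$ are the only shortest paths to $Y$, up to their first contact with $Y$.

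Write $dx=J\,ds\,dx'$ and $\alpha=J|\nabla s|^2$. Then $J\Delta-\partial_s\alpha\partial_s$ is an elliptic operator on $Y$ in divergence form. So if $(P-E)u=f$, the function $U=\alpha^{1/2}u$, viewed as a function of $s$ with values in $L^2(Y)$, satisfies
\begin{equation}\label{normal}
h^2U''=\big(\Lambda_s+Q(s)-C_1\eps\big)U-\tilde f,\qquad \tilde f=\alpha^{-1/2}Jf .
\end{equation}
Here
$$\Lambda_s=-h^2\dv_{x'}(B_s\nabla_{x'})+C_1\eps-(E-E_0)|\nabla s|^{-2}+h^2q,$$
with $B_s>0$ and $q$ smooth. Fixing $C_1$ large, we get
\begin{equation}\label{Lambda}
\la\Lambda_sU,U\ra\asymp\|h\nabla_{x'}U\|^2+\eps\|U\|^2,\qquad \partial_s\Lambda_s\leq K_0\Lambda_s ,
\end{equation}
with a constant $K_0$ that does not change when $\delta$ is decreased.

\subsection{Estimates in the Sea}
Expanding the quadratic form of $\mathcal U_\nu P\mathcal U_\nu^{-1}$ at $\nu=ih$ gives
\begin{multline}\label{taylor}
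\la P_\theta w,w\ra=\la Pw,w\ra-ih\int\big(2\,dF(h\nabla w)\cdot\overline{h\nabla w}-F\cdot\nabla V|w|^2\big)dx\\
+O(h^2)\|w\|^2_{H^1_h(|x|>R_0)} .
\end{multline}
We deduce that, for $w\in H^2(\R^n)$,
\begin{equation}\label{far}
\|w\|^2_{H^1_h(|x|>2R_0)}\leq Ch^{-1}\|(P_\theta-E)w\|\,\|w\|+Ch\|w\|^2_{H^1_h(|x|>R_0)} .
\end{equation}
Indeed, since $dF\geq\zeta$, the imaginary part of (\ref{taylor}) bounds $\int\zeta(2|h\nabla w|^2-\frac14E_0|w|^2)$ by the right-hand side of (\ref{far}). The real part of $\la(P_\theta-E)w,\zeta w\ra$ bounds $\int\zeta(\frac12E_0|w|^2-|h\nabla w|^2)$ by the same quantity. It remains to add the two inequalities.

For $0<\delta_1\leq\delta$, let $\Sigma(\delta_1)$ be the complement of $\isl\cup\{0\leq s\leq\delta_1\}$.

\begin{lem}\label{sea}
{\rm(i)} If $w\in H^2(\R^n)$ vanishes on $\{\phi\leq S/2\}$, then $\|w\|_{H^1_h}\leq Ch^{-1}\|(P_\theta-E)w\|$.

{\rm(ii)} There is $\delta_1\in(0,\delta/2)$ with the following property. For each $\eta>0$ there is $C_\eta$ such that, if $\eps$ is small, $\|u\|=1$, $f=(P_\theta-E)u$ and $\|f\|\leq1$, then
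$$\|u\|^2_{H^1_h(\Sigma(\delta_1))}\leq C_\eta h^{-1}\|f\|+\eta\|u\|^2_{H^1_h(\delta_1/2<s<\delta_1)} .$$
\end{lem}

\begin{proof}
We use semiclassical defect measures \cite[\S E.3]{DZ}. Suppose that $\eps_j\to0$, that $w_j$ is bounded in $L^2$ of an open set, and that $(P_\theta-E_j)w_j=o(h_j)$ there. Then $w_j$ is locally bounded in $H^2_h$. Any defect measure of $w_j$ is carried by $p^{-1}(E_0)$. Since $P_\theta-P$ is $h$ times a semiclassical differential operator, the support of the measure is invariant under $H_p$ above the open set.

If (i) fails, there is such a sequence on $\R^n$ with $\|w_j\|_{H^1_h}=1$, vanishing near $x_0$. By (\ref{far}) it tends to $0$ in $H^1_h(|x|>2R_0)$. By (A3) its defect measure vanishes, which is a contradiction.

For (ii), we first claim that, for small $\delta_1$, every point of $p^{-1}(E_0)$ above $\overline{\Sigma(\delta_1)}$ escapes to infinity, in at least one time direction, while staying above $\Sigma(\delta_1/2)$. If not, there is an arc of trajectory with both ends on $\{s=\delta_1/2\}$ that meets $\overline{\Sigma(\delta_1)}$. On $p^{-1}(E_0)\cap\{0\leq s\leq\delta\}$ we have $H_p^2s=-2\nabla V\cdot\nabla s+O(|\xi|^2)>0$, so this arc reaches $\{s=\delta\}$. Its duration is bounded independently of $\delta_1$, by (A3) and the strict convexity of $|x|^2$ along trajectories in $\{|x|\geq R_0\}$. Letting $\delta_1\to0$, we get a trajectory on which $\xi=0$ at two different times. By time reversal it is periodic, contradicting (A3).

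It now suffices to prove (ii) with $\eta\|u\|^2_{H^1_h(\Sigma(\delta_1/2))}$ as its last term, since the contribution of $\Sigma(\delta_1)$ can be absorbed. If this fails for some $\eta$, there are $\eps_j\to0$ and $u_j$ such that, with $\mu_j=\|u_j\|_{H^1_h(\Sigma(\delta_1/2))}=O(1)$ and $w_j=u_j/\mu_j$,
$$\|f_j\|=o(h_j\mu_j^2),\qquad\|w_j\|^2_{H^1_h(\Sigma(\delta_1))}\geq\eta .$$
Then $(P_\theta-E_j)w_j=o(h_j)$, and $w_j\to0$ in $H^1_h(|x|>2R_0)$ by (\ref{far}). By the claim, the defect measure vanishes above $\overline{\Sigma(\delta_1)}$. This is again a contradiction.
\end{proof}

\subsection{Agmon Estimate}
\begin{lem}\label{agmon}
If $\re z=E$, $|\im z|\leq h^2$, $\|u\|=1$ and $\|(P_\theta-z)u\|\leq e^{-S/h}$, then $\|e^{\min(\phi,S)/h}u\|_{H^1_h}\leq e^{o(1)/h}$.
\end{lem}

\begin{proof}
Fix a small $\tau>0$, and put $\varphi=(1-\tau)\min(\phi,S-\tau)$ and $w=e^{\varphi/h}u$. Take $\chi_0,\chi_1\in C_0^\infty(\isl)$ with $\chi_0=1$ near $\{\phi\leq S-\tau\}$ and $\chi_1=1$ near $\supp\chi_0$. Agmon's identity reads
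\begin{multline*}
\|h\nabla(\chi_1w)\|^2+\int(V-E-|\nabla\varphi|^2)\chi_1^2|w|^2\\
=\re\la e^{\varphi/h}(P-z)u,\chi_1^2w\ra+\|hw\nabla\chi_1\|^2 .
\end{multline*}
On $\supp\chi_1\setminus\{\phi\leq\tau\}$ we have $V-E-|\nabla\varphi|^2\geq c_\tau>0$. Therefore $\|\chi_1w\|_{H^1_h}\leq C_\tau(e^{\tau/h}+h\|w\|)$. Since $\varphi$ is constant on $\supp(1-\chi_0)$, Lemma \ref{sea}(i) gives
$$\|(1-\chi_0)w\|_{H^1_h}\leq C_\tau\big(h^{-1}+\|\chi_1w\|_{H^1_h}+h\|w\|\big).$$
Hence $\|w\|_{H^1_h}\leq C_\tau e^{\tau/h}$. Finally $\min(\phi,S)-\varphi\leq(S+1)\tau$, and $\tau$ is arbitrary.
\end{proof}

For a resonance with $|\im\rho|\leq h^2$, we have $\im\rho=\im\la P_\theta u,u\ra$, so (\ref{taylor}) and Lemma \ref{agmon} give the classical upper bound
\begin{equation}\label{upper}
|\im\rho|\leq Ch\|u\|^2_{H^1_h(|x|>R_0)}\leq e^{-(2S-o(1))/h}.
\end{equation}

\section{Lower Bounds in the Island}\label{island}

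In this section $u\in H^2_{\rm loc}$ is any function such that
\begin{equation}\label{adm}
\|u\|=1,\quad\|e^{\min(\phi,S)/h}u\|_{H^1_h}\leq e^{o(1)/h},\quad\|(P-E)u\|_{L^2(\phi<S)}\leq e^{-3S/2h}.
\end{equation}
We place the origin at $x_0$. The function $\phi$ is smooth near $0$, with $\phi''(0)>0$ \cite[\S3]{HS1}. Outside a small sublevel set, and in $\{\phi<S\}$, it is a constant plus the distance to a smooth compact hypersurface in a smooth Riemannian metric. The cut locus of that hypersurface is closed, and consists of the points where the minimal geodesics stop minimizing. Thus $\Omega$ is open and dense in $\{\phi<S\}$, and $\phi$ is smooth on $\Omega$, where $|\nabla\phi|^2=V-E_0$. For $x\in\Omega$, the minimal geodesic from $0$ to $x$ is the solution of
$$\dot x(t)=2\nabla\phi(x(t)),\qquad x(0)=x,\qquad t\leq0 .$$
It stays in $\Omega$. For some $\omega>0$ we have $|x(t)|+|\dot x(t)|\leq Ce^{\omega t}$, uniformly for $x$ in a compact subset of $\Omega$.

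\subsection{Along One Geodesic}
\begin{prop}\label{key}
Let $\K\subset\Omega$ be compact and $K>0$. Put $a=\chi_\K e^{\phi/h}u$, where $\chi_\K\in C_0^\infty(\Omega)$ equals $1$ near $\K$. Then, uniformly for $x\in\K$,
\begin{gather}
I(x):=\int|a(x+y)|^2e^{-2K|y|^2/h}dy\geq e^{-C\eps/h},\label{key1}\\
\int\big(|h\nabla a(x+y)|^2+|y|^2|a(x+y)|^2\big)e^{-2K|y|^2/h}dy\leq C\eps\,I(x).\label{key2}
\end{gather}
\end{prop}

\begin{proof}
The geodesics ending in $\K$, together with $0$, form a compact subset of $\Omega$. Choose $r>0$ so that its closed $2r$-neighborhood lies in $\Omega$, so that $\chi_\K=1$ within distance $r$ of $\K$, and so that $\phi''\geq c_0>0$ on $\{|x|\leq2r\}$. For $|y|\leq r$ set
$$Z(t,y)=\nabla\phi(x(t)+y)-\nabla\phi(x(t)).$$
Then $|Z|\leq L_0|y|$ for some constant $L_0$.

\emph{Step 1: a heat equation.} Let $\vartheta(t,y)$ be a smooth real weight, and put $\Psi(t,y)=\phi(x(t)+y)-\vartheta(t,y)$. Take $\chi\in C_0^\infty(|y|<r)$ equal to $1$ for $|y|\leq r/2$, and define
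$$b(t,y)=\chi(y)\,e^{\Psi(t,y)/h}\,u(x(t)+y).$$
The function $u(x(t)+y)$ is annihilated by $h\partial_t-h\dot x\cdot\nabla_y$. We add this operator to $P-E$ and conjugate by $e^{\Psi/h}$. The result is
\begin{equation}\label{heat}
h\partial_tb+Lb+Ab=R,
\end{equation}
where
$$L=-h^2\Delta+W-(E-E_0),\qquad A=h\big(X\cdot\nabla+\tfrac12\dv X\big),$$
with $X=2\nabla\Psi-\dot x$ and $W=V(x(t)+y)-E_0-|\nabla\Psi|^2-\partial_t\Psi+\dot x\cdot\nabla\Psi$. The operator $L$ is symmetric and $A$ is antisymmetric. The eikonal equation gives
\begin{equation}\label{XW}
X=2(Z-\nabla\vartheta),\qquad W=\partial_t\vartheta+\mathcal W_t(\vartheta),\qquad\mathcal W_t(\vartheta):=2Z\cdot\nabla\vartheta-|\nabla\vartheta|^2 .
\end{equation}
The remainder is $R=\chi e^{\Psi/h}((P-E)u)(x(t)+\cdot)+[L+A,\chi]\,e^{\Psi/h}u(x(t)+\cdot)$.

\emph{Step 2: the weight.} We construct $\vartheta$, independent of $x\in\K$ and vanishing to second order at $y=0$, such that for some $t_2<0$,
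\begin{equation}\label{weight}
\vartheta=\phi(y)\ \text{ for }t\leq t_2,\qquad\vartheta(0,y)=K|y|^2,\qquad\vartheta\geq c|y|^2,\qquad W\geq c|y|^2 .
\end{equation}
Let $\nu(t)$ solve $\dot\nu=(4L_0+1)\nu+4\nu^2$ with $\nu(0)=K$. It is positive for $t\leq0$ and tends to $0$ at $-\infty$. The weight $\nu|y|^2$ gives $W\geq\nu|y|^2$.

We have $|Z-\nabla\phi(y)|\leq C|x(t)||y|$. So we can choose $t_1<0$ with $\nu(t_1)\leq c_0/2$ and such that, for $t\leq t_1$,
$$Z\cdot y\geq c_0|y|^2,\qquad|Z-\nabla\phi(y)|\leq\tfrac14|\nabla\phi(y)| .$$
Modify $\nu$ on $t<t_1$ so that it is smooth, nondecreasing, and equal to a positive constant for $t\leq t_1-1$. For $t\leq t_1$ we then have
$$\mathcal W_t(\nu|y|^2)\geq2c_0\nu|y|^2,\qquad\mathcal W_t(\phi)\geq\tfrac12|\nabla\phi(y)|^2 .$$
As $\mathcal W_t$ is concave, it is at least $c|y|^2$ on all convex combinations of these two weights. We take
$$\vartheta=(1-\lambda(t))\phi(y)+\lambda(t)\nu(t)|y|^2,$$
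where the smooth function $\lambda$ increases from $0$ to $1$ on an interval $[t_2,t_1-1]$, so slowly that $\dot\lambda\phi(y)\leq c|y|^2/2$. This gives (\ref{weight}).

By (\ref{adm}) and $\vartheta\geq c|y|^2$, there is $\gamma>0$ such that $\|R(t)\|\leq e^{-2\gamma/h}$ for all $t\leq0$. Moreover,
\begin{equation}\label{decay}
|\nabla X|+|\Delta\dv X|\leq Ce^{\omega t},\qquad|\partial_tW|+|X\cdot\nabla W|\leq Ce^{\omega t}|y|^2 .
\end{equation}
On $[t_2,0]$ this holds because $X$ and $W$ vanish at $y=0$, to first and second order respectively. For $t\leq t_2$, the field $X=2(Z-\nabla\phi(y))$ is a smooth function of $(x(t),y)$ that vanishes when either argument does. Also $\partial_tW=2\partial_tZ\cdot\nabla\phi(y)$, with $\partial_tZ=O(|\dot x||y|)$. So (\ref{decay}) holds there too.

\emph{Step 3: the Rayleigh quotient.} Put $H=\|b\|^2$ and $\E=\la Lb,b\ra/H$. By (\ref{weight}),
\begin{equation}\label{coerc}
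\|h\nabla b\|^2+c\||y|b\|^2+hH\leq(\E+\eps)H .
\end{equation}
Equation (\ref{heat}) gives
\begin{gather}
h\dot H=-2\E H+2\re\la R,b\ra,\label{Hdot}\\
hH\dot\E=h\la\partial_tW\,b,b\ra-2\re\la Lb,Ab\ra-2\|(L-\E)b\|^2+2\re\la(L-\E)b,R\ra .\nonumber
\end{gather}
The last two terms add up to at most $\frac12\|R\|^2$. Integration by parts gives
$$\frac2h\re\la Lb,Ab\ra=\int\Big(2h^2\re\sum_{j,k}\partial_jX_k\,\partial_jb\,\overline{\partial_kb}-\big(X\cdot\nabla W+\tfrac{h^2}2\Delta\dv X\big)|b|^2\Big)dy .$$
With (\ref{decay}) and (\ref{coerc}), we obtain
\begin{equation}\label{Edot}
\dot\E\leq Ce^{\omega t}(\E+\eps)+\frac{\|R\|^2}{2hH}.
\end{equation}

\emph{Step 4: integration.} We start at $t_0=-h^{-2}$. At that time $x$, $\dot x$, $\Psi$ and $\partial_t\Psi$ are $O(e^{-\omega/h^2})$. By (\ref{adm}) and the definition of $b$, we get $\frac12\leq H(t_0)\leq C$ and $\|\partial_tb(t_0)\|\leq e^{-2\gamma/h}$. Then (\ref{Hdot}) shows that $|\E(t_0)|\leq Ce^{-2\gamma/h}$.

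Let $[t_0,t_*]$ be the largest subinterval of $[t_0,0]$ starting at $t_0$ on which $H\geq e^{-2\gamma/h}$. On it, Gronwall's lemma and (\ref{Edot}) give $\E+\eps\leq(\eps+Ch^{-3}e^{-2\gamma/h})\exp(Ce^{\omega t})$. Hence
\begin{equation}\label{Ebound}
\E(t)\leq C\eps e^{\omega t}+e^{-\gamma/h}.
\end{equation}
By (\ref{Hdot}), $h\frac d{dt}\ln H\geq-2\E-2e^{-\gamma/h}$. Integrating, we find $H\geq e^{-C\eps/h}$ on $[t_0,t_*]$. Since $C\eps<\gamma$, it follows that $t_*=0$.

Finally $b(0,y)=\chi(y)e^{-K|y|^2/h}a(x+y)$. The bound on $H(0)$ gives (\ref{key1}), while (\ref{coerc}) and (\ref{Ebound}) give (\ref{key2}), the region $|y|\geq r/2$ being negligible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reverse}]
The state $u$ satisfies (\ref{adm}), by Lemma \ref{agmon} and (\ref{upper}). By (\ref{key2}), the ball $|y|^2\leq2C\eps$ carries half of the integral (\ref{key1}). This is the first statement. The second follows from it, from the density of $\Omega$, and from Lemma \ref{agmon}.
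\end{proof}

\subsection{On a Level Surface}
\begin{prop}\label{level}
Let $U$ be as in \S\ref{coord}. There are constants $C,C_2$ and a level $s_*\in[-3\delta/4,-\delta/4]$, depending on $u$, such that
\begin{gather*}
\la\Lambda_{s_*}U(s_*),U(s_*)\ra\leq C_2\eps\|U(s_*)\|^2,\\
\|U(s_*)\|^2\geq h^{-1/2}N_\Gamma(h)\,e^{(2\psi(s_*)-2S-C\eps)/h}.
\end{gather*}
\end{prop}

\begin{proof}
Let $s_0=-\delta/2$. On the slab $\mathcal B=\{|s-s_0|\leq\delta/4\}$, put
$$g=\phi+\psi-S+(s-s_0)^2,\qquad\tilde u=e^{(S-\psi-(s-s_0)^2)/h}u=e^{(\phi-g)/h}u .$$
By the triangle inequality, $g\geq0$. Its zeros are the points where the minimal geodesics from $x_0$ to $Y$ cross $\{s=s_0\}$. They form a non-empty compact set $\Zc=\{s_0\}\times\Gamma\subset\Omega$. We first show that
\begin{equation}\label{slab}
\|\tilde u\|^2_{L^2(\mathcal B)}\geq N_\Gamma(h)e^{-C\eps/h},\qquad\|h\nabla\tilde u\|^2_{L^2(\mathcal B)}\leq C\eps\|\tilde u\|^2_{L^2(\mathcal B)} .
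\end{equation}

Choose $\hat g\in C^\infty(\R^n)$ equal to $g$ near $\Zc$, positive off $\Zc$, and constant outside a compact set. Apply Proposition \ref{key} with $K=\sup\|\hat g''\|$ and with $\K$ a compact neighborhood of $\Zc$. The functions $\tilde u$ and $ae^{-\hat g/h}$ coincide near $\Zc$. Away from $\Zc$ both are negligible in $H^1_h$, by (\ref{adm}), because $\min(\phi,S)+\psi-S+(s-s_0)^2$ vanishes only on $\Zc$. So it is enough to prove (\ref{slab}) for $ae^{-\hat g/h}$ on $\R^n$.

For $x\in\R^n$ define
$$G_x(x+y)=\exp\big(-\tfrac2h(\hat g(x)+\nabla\hat g(x)\cdot y+K|y|^2)\big).$$
By Taylor's formula,
\begin{equation}\label{sandwich}
e^{-3K|y|^2/h}\leq e^{2\hat g(x+y)/h}G_x(x+y)\leq e^{-K|y|^2/h}.
\end{equation}
Therefore $\int G_x\,dx\asymp h^{n/2}e^{-2\hat g/h}$ pointwise. On the other hand, $G_x=c_xe^{-2K|\cdot-\hat x|^2/h}$, with $\hat x=x-\nabla\hat g(x)/2K$ and $c_x\geq e^{-2\hat g(x)/h}$. For $x$ in a small neighborhood $\K'$ of $\Zc$ we have $\hat x\in\K$, so (\ref{key1}) and (\ref{key2}) apply to the weight $G_x$. The integral of $G_x$ over $x\notin\K'$ is uniformly negligible, by (\ref{sandwich}). Integrating in $x$, we obtain
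$$\|ae^{-\hat g/h}\|^2\geq e^{-C\eps/h}h^{-n/2}\int_{\K'}e^{-2\hat g/h}dx\geq N_\Gamma(h)e^{-C'\eps/h},$$
since $\hat g=O(h)$ on the $\sqrt h$-neighborhood of $\Zc$, whose volume is at least $cN_\Gamma(h)h^{n/2}$. In the same way, $\|e^{-\hat g/h}h\nabla a\|^2\leq C\eps\|ae^{-\hat g/h}\|^2$. Now (\ref{slab}) follows from the identity, with $v=ae^{-\hat g/h}$,
$$\|e^{-\hat g/h}h\nabla a\|^2=\|h\nabla v\|^2+\|v\nabla\hat g\|^2-h\int\Delta\hat g\,|v|^2 .$$

The weight defining $\tilde u$ depends only on $s$. By (\ref{slab}), (\ref{Lambda}) and Chebyshev's inequality, if $C_2$ is large, the levels where $\la\Lambda_sU,U\ra\leq C_2\eps\|U\|^2$ carry at least half of
$$\int_{|s-s_0|\leq\delta/4}e^{2(S-\psi(s))/h}\|U(s)\|^2\,e^{-2(s-s_0)^2/h}ds\ \geq\ N_\Gamma(h)e^{-C\eps/h}.$$
Since $\int e^{-2(s-s_0)^2/h}ds\leq\sqrt{\pi h/2}$, one of these levels has the required property.
\end{proof}

\section{Crossing the Boundary of the Island}

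\begin{lem}\label{mono}
Let $U$ solve (\ref{normal}), and let $w(s)$, $m(s)$ be positive functions with
\begin{equation}\label{wm}
h^2w''=(Q-C_1\eps+m)w,\qquad K_0+2\leq\frac{m'}m\leq-4\frac{w'}w .
\end{equation}
Put $v=U/w$ and
$$\F=\|v\|^2+m^{-1}\big(\|hv'\|^2-\la\Lambda_sv,v\ra\big).$$
Then
\begin{equation}\label{Fdot}
\F'+\F\geq\frac{\la\Lambda_sv,v\ra}m-\frac{\|\tilde f\|^2}{h^2mw^2}.
\end{equation}
\end{lem}

\begin{proof}
We have $h^2v''+2h^2(w'/w)v'=(\Lambda_s-m)v-\tilde f/w$. Therefore
$$m\F'=\Big(-4\frac{w'}w-\frac{m'}m\Big)\|hv'\|^2+\Big\la\Big(\frac{m'}m\Lambda_s-\partial_s\Lambda_s\Big)v,v\Big\ra-\frac2w\re\la\tilde f,v'\ra .$$
By (\ref{wm}) and (\ref{Lambda}), this is at least $2\la\Lambda_sv,v\ra-\|hv'\|^2-\|\tilde f\|^2/(hw)^2$. It remains to add the inequality $m\F\geq\|hv'\|^2-\la\Lambda_sv,v\ra$.
\end{proof}

We now choose $w$. Let $\ell=8(K_0+2)$, and require that $\delta\leq1/(2\ell)$. With $C_*=4C_2+2C_1$, put $m_0(s)=C_*\eps(1+\ell s)$. For $|s|\leq\delta$,
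\begin{equation}\label{m0}
m_0\geq(2C_2+C_1)\eps,\qquad 2\ell/3\leq m_0'/m_0\leq2\ell .
\end{equation}
We can write $-s-C_1\eps+m_0=\beta^3(s_1-s)$, with constants $\beta=1+O(\eps)$ and $s_1=O(\eps)$. Let $M=(\mathrm{Ai}^2+\mathrm{Bi}^2)^{1/2}$, whose properties are recalled in \S\ref{airy}, and set
$$w(s)=h^{-1/6}M\big(\beta h^{-2/3}(s_1-s)\big),\qquad m=m_0+(\beta/\pi)^2w^{-4}.$$
The equation in (\ref{wm}) holds by (\ref{M1}). By (\ref{M3}), $-w'/w\geq c/\delta$ with an absolute constant $c$. So $-4w'/w\geq2\ell$ if $\delta$ is small in terms of $K_0$. Since $m'/m$ is a weighted mean of $m_0'/m_0$ and $-4w'/w$, the inequalities in (\ref{wm}) hold too. Finally, (\ref{M2}) and (\ref{M3}) give $w\geq c$ on $[-\delta,\delta]$, and
\begin{equation}\label{wsize}
\begin{aligned}
&w\leq e^{(\psi+C\eps)/h}&&\text{on }[-3\delta/4,-\delta/4],\\
&w\asymp m\asymp1,\quad w'=O(1)&&\text{on }[\delta_1/2,2\delta_1].
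\end{aligned}
\end{equation}

\section{Lower Bound on the Width}

Theorem \ref{main} will follow from the estimate
\begin{equation}\label{goal}
\|(P_\theta-E)u\|\geq h^{1/2}N_\Gamma(h)e^{-(2S+C\eps)/h}\|u\|,\qquad u\in H^2(\R^n).
\end{equation}
To prove it, let $\|u\|=1$ and $f=(P_\theta-E)u$. Since $N_\Gamma(h)=O(h^{-n/2})$, we may assume that $\|f\|\leq e^{-3S/2h}$. Then (\ref{adm}) holds by Lemma \ref{agmon}. At the level $s_*$ of Proposition \ref{level}, (\ref{m0}) gives $\la\Lambda_sv,v\ra\leq\frac12m\|v\|^2$. Hence, by (\ref{wsize}),
\begin{equation}\label{start}
\F(s_*)\geq\tfrac12\|v(s_*)\|^2\geq h^{-1/2}N_\Gamma(h)e^{-(2S+C\eps)/h}.
\end{equation}
The integral of the last term in (\ref{Fdot}) is $O(h^{-3}e^{-3S/h})$, which is $o(\F(s_*))$. We multiply (\ref{Fdot}) by $e^s$ and integrate, first from $s_*$ and then from $s'$. For $s_*\leq s'\leq s''\leq\delta$, this gives
$$\F(s_*)+\F(s')+\int_{s_*}^{s''}\frac{\la\Lambda_sv,v\ra}m\,ds\leq C\F(s'').$$
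On $[\delta_1/2,2\delta_1]$, by (\ref{wsize}) and (\ref{Lambda}),
$$\F+\frac2m\la\Lambda_sv,v\ra\asymp\|U\|^2+\|hU'\|^2+\|h\nabla_{x'}U\|^2 .$$
Integrating over $s'\in[\delta_1/2,\delta_1]$ and $s''\in[\delta_1,2\delta_1]$, we find
$$\F(s_*)+\|u\|^2_{H^1_h(\delta_1/2<s<\delta_1)}\leq C_3\|u\|^2_{H^1_h(\Sigma(\delta_1))}.$$
Lemma \ref{sea}(ii) with $\eta=1/C_3$ now gives $\F(s_*)\leq Ch^{-1}\|f\|$. With (\ref{start}), this is (\ref{goal}).

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{gamow}]
If $|\im\rho|>h^2$, then (\ref{width}) is obvious. Otherwise $\rho$ is an eigenvalue of $P_\theta$ with $\theta=h$. Its normalized eigenfunction satisfies $\|(P_\theta-E)u\|=|\im\rho|$, so (\ref{width}) follows from (\ref{goal}). Since $P_\theta-E$ has index $0$, (\ref{goal}) also bounds its inverse. Taking $R_0$ so large that $\supp\chi\subset\{|x|<R_0\}$, we get (\ref{resolv}) for one sign, and for the other by taking adjoints. The corollary follows from (\ref{width}) and (\ref{upper}).
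\end{proof}

\section{The Double Well}

We now assume (B) and prove Theorem \ref{double}. On $\Pi=\{x_1<0\}$, consider the quadratic forms
$$\int_\Pi\big(|h\nabla u|^2+V|u|^2\big)dx+\mu h\|u\|^2_{L^2(Y)},\qquad0\leq\mu\leq1 .$$
Their $k$-th eigenvalue $\lambda_k(\mu)$ is nondecreasing in $\mu$, with $\lambda_k(0)=\lambda_k^+\geq E_0$ and $\lambda_k(1)\leq\lambda_k^-$. For small $\eps_0$ it lies below the essential spectrum. By analytic perturbation theory, it is continuous and piecewise analytic, and $\lambda_k'(\mu)=h\|u\|^2_{L^2(Y)}$ for a normalized eigenfunction $u$. It is therefore enough to show that every normalized eigenfunction, with eigenvalue $E$ and $\eps=E-E_0+h$ small, satisfies
\begin{equation}\label{wall}
\|u\|^2_{L^2(Y)}\geq h^{-1/2}N_\Gamma(h)e^{-(2S+C\eps)/h},
\end{equation}
uniformly in $\mu\in[0,1]$.

The boundary term is nonnegative. So Agmon's identity, with the weight $(1-\tau)\min(\phi,S+1)$ and no cut-off, gives
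\begin{equation}\label{agmon2}
\|e^{\min(\phi,S+1)/h}u\|_{H^1_h(\Pi)}\leq e^{o(1)/h}.
\end{equation}
In particular (\ref{adm}) holds, with norms taken on $\Pi$.

Take $\chi\in C_0^\infty(Y)$ equal to $1$ on $Y\cap\{\phi\leq S+2\}$. In $\Pi$, near $\supp\chi$, the function $s=-d(\cdot,Y)$ is smooth up to $Y$. It satisfies (\ref{eik}) with $Q=1$, and $\psi=-s$. As in \S\ref{coord}, the function $U=\alpha^{1/2}\chi(x')u$ solves (\ref{normal}) on $[-\delta,0]$, and (\ref{Lambda}) holds. Here $\tilde f$ comes from $[P,\chi]u$. If $\delta\leq1$, it is supported in $\{\phi\geq S+1\}$, so it is $O(e^{-(S+1/2)/h})$ in $L^2$ by (\ref{agmon2}). Since $\chi=1$ near $\Gamma$, Propositions \ref{key} and \ref{level} hold with the same proofs.

We apply Lemma \ref{mono} with $m_0$ as in (\ref{m0}), and with
$$\kappa=m_0+e^{s/h},\qquad w(s)=\exp\Big(\frac1h\int_s^0(1+\kappa)\Big).$$
The equation in (\ref{wm}) holds with
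$$m=2m_0+e^{s/h}+\kappa^2+(C_1-hC_*\ell)\eps .$$
For small $\eps$ we have
$$\kappa\leq m\leq5\kappa,\qquad\kappa'\leq m'\leq2(1+\kappa)\kappa',\qquad2\ell/3\leq\kappa'/\kappa\leq1/h .$$
Therefore $K_0+2\leq2\ell/15\leq m'/m\leq2(1+\kappa)/h\leq-4w'/w$, which completes (\ref{wm}). Also $1\leq w\leq e^{(\psi+C\eps)/h}$, so (\ref{start}) holds. The integral of the last term in (\ref{Fdot}) is $O(h^{-3}e^{-(2S+1)/h})=o(\F(s_*))$. Hence $\F(s_*)\leq C\F(0)$.

At $s=0$ we have $w=1$, $hw'=O(1)$ and $m\geq1$. Moreover $\nabla s$ is normal to $Y$, where $h\partial_{x_1}u=-\mu u$. Thus $\F(0)\leq C\|u\|^2_{L^2(Y)}$. This proves (\ref{wall}), and Theorem \ref{double}.\qed

\section{Appendix}

\subsection{The Function $s$}
\begin{lem}\label{airycoord}
Under (A2) and (A3), there is a smooth function $s$ near $Y$ with $s|_Y=0$, $\nabla s\neq0$, $s<0$ in $\isl$, and $V-E_0=-s|\nabla s|^2$.
\end{lem}

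\begin{proof}
On the side of $Y$ where $\pm(V-E_0)\geq0$, solve $\dot x=2\xi$, $\dot\xi=\pm\nabla V(x)$, with $x(0)=x'\in Y$ and $\xi(0)=0$. The solution $x$ is even in $t$, so it is a smooth function of $(t^2,x')$. Since $x=x'\pm t^2\nabla V(x')+O(t^4)$, the pair $(t^2,x')$ is a system of coordinates on that side, up to $Y$.

The initial set $Y\times\{0\}$ is isotropic. So, by Hamilton--Jacobi theory, $\mathcal A=\int_0^t2|\xi|^2dt$ satisfies $|\nabla\mathcal A|^2=|V-E_0|$ for $t>0$. Moreover $\mathcal A$ is $t^3$ times a positive smooth function of $(t^2,x')$. Hence $s=\mp(3\mathcal A/2)^{2/3}$ is smooth up to $Y$ and solves the equation on that side.

It remains to compare the two sides. Write $s\sim\sum_{k\geq1}c_k(x')r^k$, where $r$ is the signed Euclidean distance to $Y$. The equation gives $c_1^3=|\nabla V|$. For $k\geq2$, it expresses $(2k+1)c_1^2c_k$ in terms of $V$ and $c_1,\dots,c_{k-1}$. So the two Taylor series agree.
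\end{proof}

\subsection{The Airy Modulus}\label{airy}
The function $M=(\mathrm{Ai}^2+\mathrm{Bi}^2)^{1/2}$ satisfies \cite[\S\S9.7, 9.8, 9.11]{DLMF}
\begin{equation}\label{M1}
M''=xM+\pi^{-2}M^{-3},\qquad M(x)^2=\pi^{-3/2}\int_0^\infty t^{-1/2}e^{xt-t^3/12}dt,
\end{equation}
and, as $|x|\to\infty$,
\begin{equation}\label{M2}
M(x)\sim\pi^{-1/2}|x|^{-1/4}\exp\big(\tfrac23x_+^{3/2}\big).
\end{equation}
The integral shows that $M'>0$, that $M'/M\sim1/(4|x|)$ at $-\infty$, and that $M'/M\sim\sqrt x$ at $+\infty$. In particular,
\begin{equation}\label{M3}
\frac{M'(x)}{M(x)}\geq\frac c{1+|x|}\ \text{ on }\R,\qquad\frac{M'(x)}{M(x)}\leq\frac C{1+|x|}\ \text{ for }x\leq0 .
\end{equation}

\end{document}
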